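\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb,geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{assum}{Assumption}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\ep}{\varepsilon}
\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\tr}{\operatorname{tr}}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title{Nonlinear stochastic Volterra controls: Classical solutions of the Bellman equation and optimal causal feedback strategies}
\author{Claude}
\date{Autonomous unpublished manuscript}

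\begin{document}
\maketitle

\begin{abstract}
We prove an Evans--Krylov theorem for the control of nonlinear stochastic Volterra integral equations. The kernel may be singular, matrix-valued and of non-convolution type, and fractional kernels of every Hurst index are allowed. The control enters the drift and a uniformly elliptic diffusion coefficient. For bounded Lipschitz coefficients, with no convexity assumption, the value functional is the unique classical solution of a fully nonlinear Bellman equation on a space of forward curves. Its first and second derivatives along the kernel are H\"older continuous and determine all optimal controls. For smooth data, a running cost and a Lipschitz minimizer of the Hamiltonian, the resulting nonlinear closed-loop system has a unique strong solution, which gives the unique optimal control.
\end{abstract}

\noindent\textbf{Keywords:} Stochastic Volterra integral equation; causal feedback strategy; Bellman equation; Evans--Krylov theorem.

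\section{Introduction}

This paper is about feedback control of the stochastic Volterra integral equation (SVIE)
\begin{equation}\label{state}
X(t)=\theta(t)+\int_{t_0}^tK(t,s)\rd Y(s),\qquad \mathrm{d}Y(s)=b(s,X(s),u(s))\rd s+\sigma(s,X(s),u(s))\rd W(s).
\end{equation}
Here $u$ is a control with values in a compact set $U$, $\theta$ is a deterministic free term, and $W$ is a Brownian motion. The main example of a kernel is $K(t,s)=(t-s)^{H-1/2}$ with $0<H<1/2$. The cost and the value functional are
\begin{equation}\label{cost}
J(t_0,\theta;u):=\bE\Bigl[\int_{t_0}^Tf(s,X(s),u(s))\rd s+g(X(T))\Bigr],\qquad V(t_0,\theta):=\inf_uJ(t_0,\theta;u).
\end{equation}
With $a:=\sigma\sigma^\top$, and for a pair $\pi=(p,\Sigma)$ of a vector and a symmetric matrix, put
\[
\cH(t,x,u,\pi):=\tfrac12\tr(a(t,x,u)\Sigma)+\langle b(t,x,u),p\rangle+f(t,x,u),\qquad F(t,x,\pi):=\min_{u\in U}\cH(t,x,u,\pi).
\]

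When $K$ is the identity and $\theta$ is constant, \eqref{state} is a stochastic differential equation (SDE). If $a$ is uniformly elliptic, the theorem of Evans \cite{Ev82} and Krylov \cite{Kr82}, together with its extensions to H\"older coefficients \cite{Sa84,Ca89,Wa92}, shows that $V$ is a classical solution of $\partial_tV+F(t,x,\partial_xV,\partial_x^2V)=0$. A control is then optimal exactly when it minimizes $\cH$ at the derivatives of $V$. When the control enters the noise, the feedback law contains $\partial_x^2V$, so second-order regularity is needed even to write it down.

For a general kernel, $X$ is neither Markovian nor a semimartingale. Following Viens and Zhang \cite{ViZh19} and Hamaguchi and Wang \cite{HaWa1}, one takes as the state at time $t$ the \emph{forward state}
\[
\Theta_t(r):=\theta(r)+\int_{t_0}^{t\wedge r}K(r,s)\rd Y(s),\qquad\text{so that }X(t)=\Theta_t(t).
\]
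A \emph{causal feedback strategy} chooses $u(t)$ as a function of $t$ and $\Theta_t|_{[t,T]}$. Hamaguchi and Wang proved in \cite{HaWa1} that linear strategies give well-posed closed-loop systems for linear SVIEs. In \cite{HaWa2} they found the optimal strategies for quadratic costs. Their method relies on $V$ being quadratic in $\theta$.

For the nonlinear problem, dynamic programming formally gives
\begin{equation}\label{bellman}
\partial_tV(t,\theta)+F\bigl(t,\theta(t),DV(t,\theta),D^2V(t,\theta)\bigr)=0,\qquad V(T,\theta)=g(\theta(T)),
\end{equation}
where $D$ is the derivative in the direction of the curve $K(\cdot,t)$. This equation is fully nonlinear and infinite-dimensional. It is elliptic only in finitely many directions. These directions move with $t$, and they blow up at the point $r=t$ at which the coefficients evaluate the curve.

We prove that \eqref{bellman} nevertheless has a classical theory. There are three main results.
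\begin{itemize}
\item[(i)] For bounded Lipschitz coefficients and uniformly elliptic $a$, the derivatives in \eqref{bellman} exist and are H\"older continuous, and $V$ is the unique classical solution (Theorem~\ref{main}).
\item[(ii)] A control is optimal if and only if it minimizes $\cH$ at these derivatives. The minimizing strategy, sampled on a time grid, is nearly optimal with a polynomial rate (Theorem~\ref{verif}).
\item[(iii)] For smooth data with $g=0$ and a Lipschitz minimizer of $\cH$, the closed-loop system of this strategy has a unique strong solution. Its outcome is the unique optimal control (Theorem~\ref{strong}).
\end{itemize}

Let us compare these results with earlier work. Feedback for linear-quadratic Volterra problems is also studied in \cite{AbMiPh21,GoWa24,WaYoZh22}. For nonlinear problems with completely monotone kernels, feedback controls are constructed in \cite{BoCoMa12,CoMa15} and recently by Bolli and de Feo \cite{BoFe26}, whose work is the closest to ours. In these papers the diffusion coefficient is not controlled, so the Bellman equation is semilinear. Classical solutions of path-dependent equations for uncontrolled SVIEs with smooth data are studied in \cite{ViZh19,WaYoZh20,BoJaPa23}. For controlled diffusion coefficients and singular kernels, Hamaguchi \cite{Ha25} proved a maximum principle, and C\'ardenas, Pulido and Serrano \cite{CaPuSe22} proved existence of optimal relaxed controls. Both are open-loop results. To our knowledge, second-order regularity of $V$ and a well-posed optimal closed loop were not known for nonlinear SVIEs with singular kernels and controlled noise. Strong solvability is delicate here: pathwise uniqueness already fails for the square-root coefficient \cite{Hu26,Ne26}.

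The proof of (i) starts from a comparison of norms. During a time step of length $h$, the forward state moves by $K(\cdot,t)(Y(t+h)-Y(t))$ plus an error. In $L^2$, where $V$ is easily seen to be Lipschitz, this error has size $h^{1/2+H}$ and cannot be neglected. In $L^1$ it has size $h^{1+H}=o(h)$ for every $H>0$. Therefore an $L^1$-Lipschitz bound for $V$ makes the problem finite-dimensional at small scales, and this bounds $D^2V$. Conversely, a bound for $D^2V$ gives an $L^1$-Lipschitz bound, by running two initial curves with the same process $Y$. The first implication gains a small factor, so the two estimates close.

The iteration over scales is the method of Safonov \cite{Sa84} and Caffarelli \cite{Ca89}. The use of piecewise constant feedback follows Krylov \cite{Kr80}. For (iii) we recover derivatives from Gaussian weights, as in Malliavin-type formulas, and choose the weights to cancel the long tail of the kernel.

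Section~\ref{sec2} contains the assumptions and the basic estimates. Section~\ref{sec3} treats the Bellman equation, and Section~\ref{sec4} treats feedback strategies. The three main theorems are proved in Appendix~\ref{app}.

\subsection*{Notation}

$W$ is an $\ell$-dimensional Brownian motion on Wiener space, with its augmented filtration. A control is a progressively measurable process with values in a compact metric space $U$. Matrices carry the Frobenius norm, $\bS^m$ is the space of symmetric matrices, and $\|\cdot\|_q$ is the norm of $L^q(\Omega)$. We fix $T>0$ and $0<\beta<H<1/2$, and set
\[
\kappa:=2/\beta>4,\qquad \mu:=1\ \text{ if }g\ne0,\qquad\mu:=H\ \text{ if }g=0.
\]
The space of curves is $\cX:=L^2([0,T],\mathrm{d}r+\delta_T;\bR^d)$. We write
\begin{gather*}
|\theta|_{2,t}^2:=\int_t^T|\theta(r)|^2\rd r+|\theta(T)|^2,\qquad
|\theta|_{1,t}:=\int_t^T(T-r)^{H-\mu}|\theta(r)|\rd r+\mathbf 1_{\{\mu=1\}}|\theta(T)|,\\
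\Lambda(t,\theta):=1+\sup_{t\le r<r'\le T}\frac{|\theta(r')-\theta(r)|}{(r'-r)^\beta},\qquad
\varpi(t,\theta):=\frac{T\Lambda(t,\theta)}{T-t}\ge1.
\end{gather*}
In $\Lambda$ we use the representative of $\theta$ that is continuous on $[t,T]$, and $\Lambda:=\infty$ if there is none. The set of input conditions is $\cD:=\{(t,\theta)\mid t<T,\ \Lambda(t,\theta)<\infty\}$. For two points of $\cD$ put
\[
\fd=\fd\bigl((t,\theta),(t',\theta')\bigr):=|t-t'|+|\theta(t)-\theta'(t')|+|\theta-\theta'|_{2,t\wedge t'}.
\]
The norm of $C^\beta:=C^\beta([0,T];\bR^d)$ is $|\cdot|_\beta$. A constant is \emph{universal} if it depends only on $T,H,\beta$, the dimensions, and the constant $L$ below. Unless we say otherwise, $C$ is universal. The letters $n\ge1$ and $\gamma\in(0,1]$ denote exponents which may change from line to line.

\section{Controlled SVIEs and the value functional}\label{sec2}

The following assumption is in force throughout.

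\begin{assum}\label{A1}
There is $L\ge1$ with the following properties.
\begin{itemize}
\item The kernel $K:\{0\le s<t\le T\}\to\bR^{d\times m}$ is $C^1$, and
\[
|K(t,s)|+(t-s)\bigl(|\partial_tK(t,s)|+|\partial_sK(t,s)|\bigr)\le L(t-s)^{H-1/2}.
\]
\item The map $(b,\sigma,f):[0,T]\times\bR^d\times U\to\bR^m\times\bR^{m\times\ell}\times\bR$ is continuous. Each $\varphi\in\{b,\sigma,f\}$ satisfies $|\varphi|\le L$ and $|\varphi(t,x,u)-\varphi(t',x',u)|\le L(|t-t'|^H+|x-x'|)$. The function $g$ is $L$-Lipschitz.
\item $a(t,x,u)\ge L^{-1}I_m$ for all $(t,x,u)$.
\end{itemize}
\end{assum}

\begin{rem}
No monotonicity, invertibility or convolution structure is required of $K$. Its entries may be fractional kernels with different Hurst indices in $(0,1)$, since $H$ can be decreased. The restrictions are that the coefficients are bounded, that drift and noise act through the same kernel, and that $a$ is elliptic. In particular, our results do not contain the linear-quadratic theory of \cite{HaWa1,HaWa2}. Without ellipticity, $V$ can fail to be differentiable even for SDEs.
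\end{rem}

Assumption~\ref{A1} gives
\begin{equation}\label{Hlip}
|\cH(t,x,u,\pi)-\cH(t',x',u,\pi')|\le C|\pi-\pi'|+C(1+|\pi'|)(|t-t'|^H+|x-x'|),
\end{equation}
and the same bound for $F$. For $s<T$ let $k(s):=K(\cdot,s)\mathbf 1_{(s,T]}$, regarded as a linear map from $\bR^m$ to $\cX$. At distance $z$ from the diagonal, an increment of $K$ of length $\Delta$ in either variable is at most $C\min\{z^{H-1/2},\Delta z^{H-3/2}\}$. Hence, for $s\le s'<T$ and $h>0$,
\begin{gather}
|k(s)|_{2,0}\le C(T-s)^{H-1/2},\qquad |k(s)-k(s')|_{2,0}\le C(T-s')^{-3/2}(s'-s)^H,\label{k1}\\
\Lambda(t+h,\theta+k(t)y)\le\Lambda(t+h,\theta)+C|y|/\sqrt h.\label{k2}
\end{gather}

A \emph{driver} from time $t_0$ is an $\bR^m$-valued It\^o process $Y$ that vanishes on $[0,t_0]$ and whose drift $b_s$ and diffusion coefficient $\sigma_s$ are bounded by $L$. It may be defined on any filtered probability space. For deterministic $\varphi$ and $q\ge2$, the Burkholder--Davis--Gundy inequality gives
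\begin{equation}\label{bdg}
\Bigl\|\int\varphi\rd Y\Bigr\|_q\le C_q\Bigl(\int|\varphi|^2\rd s\Bigr)^{1/2}.
\end{equation}

\begin{lemm}\label{moments}
Let $Y$ be an It\^o process with bounded coefficients $b_s,\sigma_s$. The field $Z(r,t):=\int_0^{t\wedge r}K(r,s)\rd Y(s)$ has a version whose $\beta$-H\"older norm $\xi$ on $[0,T]^2$ satisfies
\[
\bE[\xi^q]\le C_q\,\bE\int_0^T(|b_s|+|\sigma_s|)^q\rd s,\qquad q>3/(H-\beta).
\]
\end{lemm}

\begin{proof}
An increment of $Z$ of length $\Delta$ in either variable has the form $\int\varphi\rd Y$. With $1/q'=1/2-1/q$, the bounds on $K$ give $\|\varphi\|_{L^{q'}(0,T)}\le C_q\Delta^{H-1/q}$. By the Burkholder--Davis--Gundy and H\"older inequalities, the $q$-th moment of the increment is at most $C_q\Delta^{qH-1}\bE\int(|b_s|+|\sigma_s|)^q\rd s$. Kolmogorov's criterion in two parameters applies because $\beta<H-3/q$.
\end{proof}

For a driver from $t_0$ we put $\Theta_t:=\theta+\int_{t_0}^tk\rd Y:=\theta+Z(\cdot,t)$. All moments of $\xi$ are then bounded by constants that do not depend on the driver. If $(t_0,\theta)\in\cD$, then for $t,t'\in[t_0,T)$,
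\begin{equation}\label{path}
\Lambda(t,\Theta_t)\le\Lambda(t_0,\theta)+\xi,\qquad
\fd\bigl((t,\Theta_t),(t',\Theta_{t'})\bigr)\le C(\Lambda(t_0,\theta)+\xi)|t-t'|^\beta.
\end{equation}

\begin{lemm}\label{basic}
For each $(t_0,\theta)\in[0,T]\times\cX$ and each control, \eqref{state} has a unique square-integrable adapted solution. For $t_0\le t_1\le T$,
\begin{gather}
V(t_0,\theta)=\inf_u\bE\Bigl[\int_{t_0}^{t_1}f(s,X(s),u(s))\rd s+V(t_1,\Theta_{t_1})\Bigr],\label{dpp}\\
|V(t_0,\theta)-V(t_1,\theta')|\le C|\theta-\theta'|_{2,t_0}+C\Bigl(\int_{t_0}^{t_1}(T-s)^{2H-1}\rd s\Bigr)^{1/2}.\label{crude}
\end{gather}
If $V'$ is the value for another kernel $K'$ satisfying Assumption~\ref{A1}, then $|V-V'|^2\le C\sup_t\int_0^t|K-K'|^2(t,s)\rd s$.
\end{lemm}

\begin{proof}
Consider two solutions with the same control and with data $(\theta,K)$ and $(\theta',K')$. The function $e(t):=\bE|X(t)-X'(t)|^2$ satisfies
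\[
e(t)\le C|\theta(t)-\theta'(t)|^2+C\int_0^t|K-K'|^2(t,s)\rd s+C\int_{t_0}^t(t-s)^{2H-1}e(s)\rd s.
\]
Integrating against $\exp(-ct)$ with $c$ large absorbs the last term. This bounds $\int e\rd t$ and hence the difference of the running costs. The same computation makes the Picard map a contraction.

For the terminal cost we need a little more, because $(T-s)^{2H-1}$ is unbounded. \emph{When $g\ne0$, we therefore take the measure $\mathrm{d}r$ in the definitions of $\cX$ and $|\cdot|_{2,t}$ to be $(T-r)^{2H-1}\rd r$.} Since
\[
\int_s^T(T-t)^{2H-1}(t-s)^{2H-1}e^{-c(t-s)}\rd t\le o(1)\,(T-s)^{2H-1}\quad\text{as }c\to\infty,
\]
uniformly in $s$, the same argument bounds $\int(T-t)^{2H-1}e(t)\rd t$, and then $e(T)$. The estimates \eqref{k1} hold for this measure as well: split the integrals at the midpoint of $[s,T]$, or of $[s',T]$. The measure is finite, so \eqref{path} is also unchanged. Thus $J$ is Lipschitz for $|\cdot|_{2,t_0}$ and stable in $K$, uniformly in $u$.

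After time $t_1$, $X$ solves \eqref{state} with free term $\Theta_{t_1}$. Conditioning on the Brownian path up to $t_1$ gives ``$\ge$'' in \eqref{dpp}. For ``$\le$'', partition the separable space $\cX$ into countably many Borel sets of diameter at most $\ep$. On each set use, after $t_1$, an $\ep$-optimal control for one of its points that depends only on the later increments of $W$. This is the usual argument; see \cite[Chapter 4]{YoZh99}. Finally, \eqref{dpp}, \eqref{k1} and \eqref{bdg} give the time regularity in \eqref{crude}.
\end{proof}

From now on, $\cX$ and $|\cdot|_{2,t}$ are always understood with the measure fixed in this proof. In a single formula,
\[
|\theta|_{2,t}^2=\int_t^T(T-r)^{(2H-1)\mathbf 1_{\{\mu=1\}}}|\theta(r)|^2\rd r+|\theta(T)|^2.
\]

\section{Classical solutions of the Bellman equation}\label{sec3}

The parameter $\nu$ in the next definition is needed only to approximate $K$ by smoother kernels. We call $\nu\ge0$ \emph{admissible} if $\nu|\partial_sK|\le1$ everywhere. The value $\nu=0$ is always admissible.

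\begin{defi}\label{regular}
Let $\nu$ be admissible. A functional $\Phi:[0,T]\times\cX\to\bR$ is \emph{$\nu$-regular} if the following hold with some constants $C,n$ and $\delta\in(0,1)$, which may depend on $\Phi$.
\begin{itemize}
\item[(R1)] $|\Phi(t,\theta)-\Phi(t',\theta')|\le C(|t-t'|^H+|\theta-\theta'|_{2,t\wedge t'})$.
\item[(R2)] For $(t,\theta),(t,\theta')\in\cD$,
\[
|\Phi(t,\theta)-\Phi(t,\theta')|\le C\bigl(\Lambda(t,\theta)+\Lambda(t,\theta')\bigr)^n\bigl(|\theta-\theta'|_{1,t}+\nu|\theta-\theta'|_{2,t}\bigr).
\]
\item[(R3)] At each $(t,\theta)\in\cD$ there is $(\partial_t\Phi,D\Phi,D^2\Phi)\in\bR\times\bR^m\times\bS^m$ such that, for $s\in[0,T-t]$ and $y\in\bR^m$,
\[
\bigl|\Phi(t+s,\theta+k(t)y)-\Phi(t,\theta)-s\,\partial_t\Phi-\langle D\Phi,y\rangle-\tfrac12\langle D^2\Phi\,y,y\rangle\bigr|\le C\varpi(t,\theta)^n(s+|y|^2)^{1+\delta}.
\]
\end{itemize}
We write $\pi_\Phi:=(D\Phi,D^2\Phi)$. A \emph{classical solution} of \eqref{bellman} is a $0$-regular functional that satisfies the equation at every point of $\cD$, together with the terminal condition.
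\end{defi}

\begin{rem}
The directions $k(t)$ are those that occur in the It\^o formula of \cite{ViZh19}. Unlike \cite{ViZh19}, we do not require differentiability in other directions. This can fail under Assumption~\ref{A1}, as the case $K=0$ shows. For $K=I$ and constant curves, (R3) is the usual interior $C^{1+\delta,2+2\delta}$ regularity when $\delta<1/2$.
\end{rem}

For a polynomial $P(s,y)=c+c's+\langle p,y\rangle+\frac12\langle\Sigma y,y\rangle$, scaling and equivalence of norms give
\begin{equation}\label{poly}
h|c'|+\sqrt h\,|p|+h|\Sigma|\le C\sup\{|P(s,y)|\mid 0\le s\le h,\ |y|\le\sqrt h\}.
\end{equation}
In particular, the derivatives in (R3) are unique. They are Borel functions, being limits of difference quotients.

\begin{lemm}\label{holder}
Let $\Phi$ be $\nu$-regular and $\nabla\Phi:=(\partial_t\Phi,\pi_\Phi)$. There are $C,n,\gamma$, depending also on the constants in Definition~\ref{regular}, such that on $\cD$
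\[
|\nabla\Phi|\le C\varpi^n,\qquad |\nabla\Phi(t,\theta)-\nabla\Phi(t',\theta')|\le C\bigl(\varpi(t,\theta)+\varpi(t',\theta')\bigr)^n\fd^\gamma.
\]
\end{lemm}

\begin{proof}
The first bound follows from (R1), (R3), \eqref{k1} and \eqref{poly} with $h=T-t$. It implies the second when $\fd>1$. Let $\fd\le1$ and $t\le t'$, and let $\varpi$ be the sum of the two weights. For $s\le h\le T-t'$ and $|y|\le\sqrt h$, (R1) and \eqref{k1} give
\[
|\Phi(t+s,\theta+k(t)y)-\Phi(t'+s,\theta'+k(t')y)|\le C\varpi^2\fd^H.
\]
By (R3) and \eqref{poly}, the derivatives differ by at most $C\varpi^n(\fd^H/h+h^\delta)$. Take $h=(T-t')\fd^{H/2}$, or let $h\downarrow0$ if $\fd=0$.
\end{proof}

The next lemma is the reason for using an $L^1$ norm.

\begin{lemm}\label{bridge}
Let $\nu$ be admissible, $\rho:=T-t$ and $0\le s\le h\le\rho/4$. For a driver $Y$ put $\cE:=\int_{t+s}^{t+h}(k(r)-k(t))\rd Y(r)$. Then, for $q\ge2$,
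\[
\bigl\||\cE|_{1,t+h}+\nu|\cE|_{2,t+h}\bigr\|_q\le C_qh^{1+H}\rho^{-\mu}.
\]
\end{lemm}

\begin{proof}
For $r\ge t+h$, \eqref{bdg} gives $\|\cE(r)\|_q\le C_qh^{3/2}(r-t)^{H-3/2}$. Here we use the bound on $\partial_sK$ if $r\ge t+2h$, and the bound on $K$ otherwise. By Minkowski's inequality, the interval $[t+h,t+\rho/2]$ contributes at most $C_q\rho^{H-\mu}h^{1+H}$ to the first norm. The interval $[t+\rho/2,T]$ contributes at most $C_qh^{3/2}\rho^{2H-1/2-\mu}$. If $\mu=1$, the point $T$ contributes at most $C_qh^{3/2}\rho^{H-3/2}$. By admissibility, the term with $\nu$ is at most $C_qh^{3/2}$. Since $h\le\rho\le T$, each of these is at most $C_qh^{1+H}\rho^{-\mu}$.
\end{proof}

\begin{lemm}[It\^o's formula]\label{ito}
Let $\Phi$ be $\nu$-regular, $(t_0,\theta)\in\cD$, and $Y$ a driver from $t_0$. For $t_0\le t_1<T$,
\[
\Phi(t_1,\Theta_{t_1})=\Phi(t_0,\theta)+\int_{t_0}^{t_1}\bigl\{\partial_t\Phi+\tfrac12\tr(\sigma_r\sigma_r^\top D^2\Phi)\bigr\}(r,\Theta_r)\rd r+\int_{t_0}^{t_1}\langle D\Phi(r,\Theta_r),\mathrm{d}Y(r)\rangle.
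\]
All moments of the integrands are bounded on $[t_0,t_1]$.
\end{lemm}

\begin{proof}
Let $r\in[t_0,t_1]$, $h\le(T-t_1)/4$ and $\Delta Y:=Y(r+h)-Y(r)$. By (R2), \eqref{k2}, \eqref{path} and Lemma~\ref{bridge}, replacing $\Theta_{r+h}$ by $\Theta_r+k(r)\Delta Y$ changes $\Phi(r+h,\cdot)$ by $O(h^{1+H})$ in every $L^q$. Then (R3) gives
\begin{equation}\label{onestep}
\Phi(r+h,\Theta_{r+h})-\Phi(r,\Theta_r)=h\,\partial_t\Phi+\langle D\Phi,\Delta Y\rangle+\tfrac12\langle D^2\Phi\,\Delta Y,\Delta Y\rangle+o(h)
\end{equation}
in every $L^q$, uniformly in $r$, with derivatives evaluated at $(r,\Theta_r)$. By Lemma~\ref{holder} and \eqref{path}, these derivatives are continuous adapted processes with bounded moments. Sum \eqref{onestep} over a uniform partition and let the mesh tend to zero.
\end{proof}

We can now state the first main result.

\begin{theo}\label{main}
Under Assumption~\ref{A1}, $V$ is the unique classical solution of \eqref{bellman}. Its constants in Definition~\ref{regular} are universal. Moreover, on $\cD$,
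\begin{align}
|DV(t,\theta)|+|D^2V(t,\theta)|&\le C(T-t)^{H-\mu}\Lambda(t,\theta)^\kappa,\label{mainbound}\\
|V(t,\theta)-V(t,\theta')|&\le C\bigl(\Lambda(t,\theta)+\Lambda(t,\theta')\bigr)^\kappa|\theta-\theta'|_{1,t}.\label{mainlip}
\end{align}
\end{theo}

\begin{proof}
See Appendices~\ref{app2} and~\ref{app3}.
\end{proof}

\begin{rem}
The rate $(T-t)^{H-1}$ is optimal. In dimension one take $K(t,s)=(t-s)^{H-1/2}$, $b=f=0$, $\sigma=1$ and $g(x)=|x|$. Then $D^2V(t,0)=c(T-t)^{H-1}$ with $c>0$.
\end{rem}

\section{Optimal causal feedback strategies}\label{sec4}

Since $U$ is compact and $\cH$ is continuous, there is a Borel map $\hat u(t,x,\pi)$ that minimizes $\cH(t,x,\cdot,\pi)$. Fix any such map, and put $\cG:=\cH-F\ge0$. Theorem~\ref{main} allows us to define the causal feedback strategy
\[
\mathbf u(t,\theta):=\hat u\bigl(t,\theta(t),DV(t,\theta),D^2V(t,\theta)\bigr),\qquad(t,\theta)\in\cD.
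\]
It depends only on $\theta|_{[t,T]}$, and it is the same for all input conditions. Its closed-loop system is
\begin{equation}\label{closed}
\begin{cases}
\displaystyle\Theta_t=\theta+\int_{t_0}^tk(s)\bigl\{b(s,X(s),u(s))\rd s+\sigma(s,X(s),u(s))\rd W(s)\bigr\},\\[2mm]
X(t)=\Theta_t(t),\qquad u(t)=\mathbf u(t,\Theta_t).
\end{cases}
\end{equation}
For $\Delta\in(0,1]$ and $r_i:=t_0+i\Delta$, the \emph{sampled outcome} is the control defined recursively by $u^\Delta(t):=\mathbf u(r_i,\Theta_{r_i})$ for $t\in[r_i,r_{i+1}\wedge T)$.

\begin{theo}\label{verif}
Let Assumption~\ref{A1} hold and let $(t_0,\theta)\in\cD$. For every control $u$,
\begin{equation}\label{gap}
J(t_0,\theta;u)-V(t_0,\theta)=\bE\int_{t_0}^T\cG\bigl(t,X(t),u(t),\pi_V(t,\Theta_t)\bigr)\rd t.
\end{equation}
Hence $u$ is optimal if and only if $u(t)$ minimizes $\cH(t,X(t),\cdot,\pi_V(t,\Theta_t))$ for a.e.\ $(t,\omega)$. The identity also holds for controls on any filtered space carrying a Brownian motion, so every weak solution of \eqref{closed} is optimal. Furthermore, with universal $C,n,\gamma$,
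\[
J(t_0,\theta;u^\Delta)\le V(t_0,\theta)+C\Lambda(t_0,\theta)^n\Delta^\gamma.
\]
\end{theo}

\begin{proof}
See Appendix~\ref{app3}.
\end{proof}

We do not claim that \eqref{closed} is solvable for every Borel minimizer. For strong solvability we use the following assumption. As in \cite{HaWa1,HaWa2}, there is now no terminal cost.

\begin{assum}\label{A2}
We have $g=0$, and the following hold with some constants $L_j$ and $L'$.
\begin{itemize}
\item $K$ is smooth in $s$, and $|\partial_s^jK(t,s)|\le L_j(t-s)^{H-1/2-j}$ for all $j\ge1$.
\item The functions $b,\sigma,f$ are differentiable in $x$. They and their $x$-gradients are uniformly Lipschitz in $(x,u)$ and uniformly $H$-H\"older in $t$.
\item The minimizer $\hat u$ is unique, and
\[
\operatorname{dist}\bigl(\hat u(t,x,\pi),\hat u(t',x',\pi')\bigr)\le L'(1+|\pi|+|\pi'|)^{L'}\bigl(|t-t'|^H+|x-x'|+|\pi-\pi'|\bigr).
\]
\end{itemize}
\end{assum}

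\begin{rem}
Fractional kernels satisfy the first condition. The other two hold if $U$ is convex, the coefficients are smooth with bounded derivatives, $b$ and $a$ are affine in $u$, and $f$ is uniformly convex in $u$. No convexity in $x$ is needed, and $J$ need not be convex in the control.
\end{rem}

The last theorem is a nonlinear counterpart of the well-posedness theorem of \cite{HaWa1} and the optimality theorem of \cite{HaWa2}.

\begin{theo}\label{strong}
Let Assumptions~\ref{A1} and~\ref{A2} hold. There are $C,n$, depending also on the constants in Assumption~\ref{A2}, such that for $t<T$ and $\theta,\eta\in C^\beta$ with $|\eta|_\beta\le1$,
\begin{equation}\label{pilip}
|\pi_V(t,\theta+\eta)-\pi_V(t,\theta)|\le C\Lambda(0,\theta)^n|\eta|_\beta.
\end{equation}
For every $(t_0,\theta)\in\cD$, the closed-loop system \eqref{closed} has a pathwise unique strong solution. Its outcome $u$ is the unique optimal control at $(t_0,\theta)$.
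\end{theo}

\begin{proof}
See Appendix~\ref{app4}.
\end{proof}

\appendix
\section{Appendix: Proofs of the main results}\label{app}

We use the Evans--Krylov theorem for equations with constant coefficients in the following form; see \cite{Kr82,Wa92}.

\begin{lemm}\label{EK}
Let $G:\bS^m\to\bR$ be concave with $G(0)=0$, and suppose that $\frac1{2L}\tr S'\le G(S+S')-G(S)\le\frac{L^2}2\tr S'$ whenever $S'\ge0$. Let $\psi$ be continuous on $(-\infty,h]\times\bR^m$ and a viscosity solution of $\partial_s\psi+G(\partial_y^2\psi)=0$ for $s<h$. Then $\psi$ is $C^{1,2}$ for $s<h$.

Fix $(s_0,y_0)$ with $r^2:=h-s_0>0$. Let $Q$ be the Taylor polynomial of $\psi$ at this point, of order one in $s$ and two in $y$, with no mixed terms. Let $\omega$ be the supremum of $|\psi|$ on $[s_0,h]\times\{|y-y_0|\le r\}$. Then
\[
\bigl(r|\partial_y\psi|+r^2|\partial^2_y\psi|+r^2|\partial_s\psi|\bigr)(s_0,y_0)\le C\omega,\qquad
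|\psi-Q|(s,y)\le C\omega\Bigl(\frac{s-s_0+|y-y_0|^2}{r^2}\Bigr)^{1+\alpha}
\]
on this cylinder. The constants $C$ and $\alpha\in(0,1)$ depend only on $m$ and $L$.
\end{lemm}

We also use the following observation. Suppose $\pi(r)$ is a given Borel function of $(r,Y(r),\Theta_r)$. On a grid $(r_i)$, define a control recursively by $u(r):=\hat u(r_i,X(r_i),\pi(r_i))$ for $r\in[r_i,r_{i+1})$. Then \eqref{Hlip} gives
\begin{equation}\label{sample}
\cG(r,X(r),u(r),\pi(r))\le C|\pi(r)-\pi(r_i)|+C(1+|\pi(r_i)|)\bigl(|r-r_i|^H+|X(r)-X(r_i)|\bigr).
\end{equation}

\subsection{From a Lipschitz bound to second derivatives}\label{app1}

In this subsection $\nu$ is admissible, and we assume that for some $M<\infty$
\begin{equation}\label{LM}
|V(t,\theta)-V(t,\theta')|\le M\bigl(\Lambda(t,\theta)+\Lambda(t,\theta')\bigr)^\kappa\bigl(|\theta-\theta'|_{1,t}+\nu|\theta-\theta'|_{2,t}\bigr)\quad\text{on }\cD.
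\end{equation}
Universal constants do not depend on $M$ or $\nu$.

Fix $(t,\theta)\in\cD$. Write $\rho:=T-t$ and $\Lambda:=\Lambda(t,\theta)$. A subscript $0$ on $b,\sigma,f,F,\cG$ means that the first two arguments are frozen at $(t,\theta(t))$. Put
\[
w(s,y):=V(t+s,\theta+k(t)y).
\]
By \eqref{crude} and \eqref{k1},
\begin{equation}\label{wlip}
|w(s,y)-w(s',y')|\le C\rho^{H-1/2}\bigl(|s-s'|^{1/2}+|y-y'|\bigr),\qquad s,s'\in[0,\rho/2].
\end{equation}
The \emph{model polynomial} with coefficients $(c,p,\Sigma)$ is
\[
P(s,y):=c-sF_0(p,\Sigma)+\langle p,y\rangle+\tfrac12\langle\Sigma y,y\rangle.
\]
We measure errors at scale $h$ by
\[
[\![\varphi]\!]_h:=\sup_{0\le s\le h,\ y\in\bR^m}\frac{|\varphi(s,y)|}{h\langle y\rangle_h^\kappa},\qquad\langle y\rangle_h:=1+\frac{|y|}{\sqrt h}.
\]

\begin{lemm}\label{improve}
Let $0<h\le\rho/4$ and $0<\lambda\le1/4$. Let $P$ be a model polynomial with coefficients $(c,p,\Sigma)$, and put
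\[
R:=[\![w-P]\!]_h,\qquad\fe:=\Lambda h^{\beta/2}(1+R+|p|+|\Sigma|)+(1+M)\Lambda^\kappa h^H\rho^{-\mu}.
\]
There is a model polynomial $P'$, with coefficients $(c',p',\Sigma')$, such that
\[
\frac{|c'-c|}h+\frac{|p'-p|}{\sqrt h}+|\Sigma'-\Sigma|\le C_1R,\qquad[\![w-P']\!]_{\lambda h}\le C_1\lambda^\alpha R+C_1\lambda^{-1}\fe,
\]
where $C_1$ is universal.
\end{lemm}

\begin{proof}
\underline{The frozen problem.} By \eqref{wlip}, $R$ is finite. For $s\le h$ define
\[
v(s,y):=\inf_u\bE\Bigl[\int_0^{h-s}\{\langle b_0(u(r)),p\rangle+f_0(u(r))\}\rd r+w\Bigl(h,y+\int_0^{h-s}\sigma_0(u(r))\rd W(r)\Bigr)\Bigr].
\]
This is the value function of an SDE problem with Lipschitz data. It is therefore a continuous viscosity solution of $\partial_sv+F_0(p,\partial_y^2v)=0$; see \cite[Chapter 4]{YoZh99}. Lemma~\ref{EK} applies to $\psi:=v-P$ with $G(S):=F_0(p,\Sigma+S)-F_0(p,\Sigma)$. By It\^o's formula for $P$,
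\[
\psi(s,y)=\inf_u\bE\Bigl[\int_0^{h-s}\cG_0(u(r),p,\Sigma)\rd r+(w-P)\Bigl(h,y+\int_0^{h-s}\sigma_0(u(r))\rd W(r)\Bigr)\Bigr].
\]
The running cost is nonnegative and vanishes for some constant control. Hence $|\psi|\le CRh\langle y\rangle_h^\kappa$ for $s\in[0,h]$, and Lemma~\ref{EK} gives
\begin{equation}\label{psi}
\sqrt{h-s}\,|\partial_y\psi(s,y)|+(h-s)|\partial_y^2\psi(s,y)|\le CRh\langle y\rangle_h^\kappa,\qquad0\le s<h.
\end{equation}
Let $(c',p',\Sigma'):=(v,\partial_yv,\partial_y^2v)(0,0)$. The first assertion follows.

Let $Q$ be the Taylor polynomial of $\psi$ at $(0,0)$. The polynomials $P+Q$ and $P'$ differ only in the coefficient of $s$, and the difference is $|F_0(p,\Sigma')-F_0(p',\Sigma')|\le CR\sqrt h\le C\fe$. Since $2+2\alpha<\kappa$, Lemma~\ref{EK} gives
\begin{equation}\label{vP}
|v-P'|(s,y)\le CRh\lambda^{1+\alpha}\langle y\rangle_{\lambda h}^\kappa+Ch\fe,\qquad0\le s\le\lambda h,\ |y|\le\sqrt h.
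\end{equation}

\underline{Removing the memory.} Let $0<s\le h/4$ and $y\in\bR^m$. Let $X,Y,\Theta$ correspond to a control $u$ and the input condition $(t+s,\theta+k(t)y)\in\cD$. Put $y_r:=y+Y(t+r)$ and
\[
\tilde w(s,y):=\inf_u\bE\Bigl[\int_{t+s}^{t+h}f(r,X(r),u(r))\rd r+w(h,y_h)\Bigr].
\]
We have $\Theta_{t+h}=\theta+k(t)y_h+\cE$, with $\cE$ as in Lemma~\ref{bridge}. By \eqref{k2} and Lemma~\ref{moments}, both $\Lambda(t+h,\Theta_{t+h})$ and $\Lambda(t+h,\theta+k(t)y_h)$ have $L^{2\kappa}$ norm at most $C\Lambda\langle y\rangle_h$. Thus \eqref{dpp}, \eqref{LM} and Lemma~\ref{bridge} give
\begin{equation}\label{ww}
|w-\tilde w|(s,y)\le CM\Lambda^\kappa\langle y\rangle_h^\kappa h^{1+H}\rho^{-\mu}\le Ch\fe\langle y\rangle_h^\kappa.
\end{equation}

\underline{Freezing the coefficients.} For $s\le r\le h$, \eqref{state} and \eqref{bdg} give
\begin{equation}\label{Xnear}
r^H+\|X(t+r)-\theta(t)\|_2\le\Lambda r^\beta+L|y|r^{H-1/2}+Cr^H\le C\Lambda h^\beta(h/r)^{1/2}\langle y\rangle_h.
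\end{equation}
Let $(\varphi,h')$ be either $(P,h)$ or $(v,h-h^3/T^2)$. In both cases $h'>s$. On $[0,h']\times\bR^m$, the function $\varphi$ is $C^{1,2}$, has derivatives of polynomial growth, and solves $\partial_s\varphi+F_0(p,\partial_y^2\varphi)=0$. Put $\pi_r:=(\partial_y\varphi,\partial_y^2\varphi)(r,y_r)$. It\^o's formula yields
\[
\bE\Bigl[\int_{t+s}^{t+h'}f\rd r+\varphi(h',y_{h'})\Bigr]-\varphi(s,y)=\bE\int_s^{h'}\bigl\{\cG(t+r,X(t+r),u(t+r),\pi_r)+e_r\bigr\}\rd r,
\]
where $e_r:=F(t+r,X(t+r),\pi_r)-F_0(p,\partial_y^2\varphi(r,y_r))$.

The term with $\cG$ is nonnegative. Its infimum over controls is zero. Indeed, the right side of \eqref{sample} tends to zero in mean with the mesh, by \eqref{path}, the moment bounds for $Y$, and the local uniform continuity of the derivatives of $\varphi$. Consequently,
\begin{equation}\label{test}
\Bigl|\inf_u\bE\Bigl[\int_{t+s}^{t+h'}f\rd r+\varphi(h',y_{h'})\Bigr]-\varphi(s,y)\Bigr|\le\sup_u\int_s^{h'}\bE|e_r|\rd r.
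\end{equation}
By \eqref{Hlip},
\[
|e_r|\le C\bigl(r^H+|X(t+r)-\theta(t)|\bigr)\bigl(1+|p|+|\partial_y^2\varphi(r,y_r)|\bigr)+C|\partial_y\varphi(r,y_r)-p|.
\]

For $\varphi=P$, \eqref{Xnear} bounds the right side of \eqref{test} by $Ch\fe\langle y\rangle_h$. Also $\bE|(w-P)(h,y_h)|\le CRh\langle y\rangle_h^\kappa$. Hence
\begin{equation}\label{far}
|\tilde w-P|(s,y)\le Ch(R+\fe)\langle y\rangle_h^\kappa,\qquad y\in\bR^m.
\end{equation}

For $\varphi=v$ and $|y|\le\sqrt h$, \eqref{psi} and \eqref{Xnear} give
\[
\bE|e_r|\le C\Lambda h^\beta(h/r)^{1/2}\Bigl(1+|p|+|\Sigma|+\frac{Rh}{h-r}\Bigr).
\]
The integral over $[s,h']$ is at most $C\Lambda h^{1+\beta}\log(T/h)(1+R+|p|+|\Sigma|)\le Ch\fe$. On the remaining interval, \eqref{wlip} and the definition of $v$ give
\[
\bE\Bigl|\int_{t+h'}^{t+h}f\rd r+w(h,y_h)-v(h',y_{h'})\Bigr|\le C(1+|p|)h^3+C\rho^{H-1/2}h^{3/2}\le Ch\fe.
\]
Therefore
\begin{equation}\label{near}
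|\tilde w-v|(s,y)\le Ch\fe,\qquad|y|\le\sqrt h.
\end{equation}

\underline{Conclusion.} Let $0<s\le\lambda h$. We claim that
\[
|w-P'|(s,y)\le Ch(\lambda^{1+\alpha}R+\fe)\langle y\rangle_{\lambda h}^\kappa.
\]
For $|y|\le\sqrt h$, add \eqref{ww}, \eqref{near} and \eqref{vP}. For $|y|>\sqrt h$, add \eqref{ww}, \eqref{far} and $|P-P'|\le CRh\langle y\rangle_h^2$. In this range $\langle y\rangle_h\le2\sqrt\lambda\,\langle y\rangle_{\lambda h}$, and $\kappa/2>1+\alpha$, so the claim follows. It extends to $s=0$ by continuity of $w$. Dividing by $\lambda h$ completes the proof.
\end{proof}

\begin{lemm}\label{iterate}
If \eqref{LM} holds, then $V$ is $\nu$-regular and satisfies \eqref{bellman}. Its constants in Definition~\ref{regular} depend only on $M$ and universal constants. There is a universal $\ep_0\in(0,1/4]$ such that, for all $\ep\in(0,\ep_0]$,
\begin{equation}\label{NM}
|\pi_V(t,\theta)|\le C(\ep^{-1}+M\ep^H)(T-t)^{H-\mu}\Lambda(t,\theta)^\kappa\quad\text{on }\cD.
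\end{equation}
\end{lemm}

\begin{proof}
Let $\delta:=\frac12\min\{\alpha,\beta\}$, and fix a universal $\lambda\le1/4$ with $C_1\lambda^\alpha\le\lambda^\delta/4$. Put
\[
A:=\rho^{H-\mu}\Lambda^\kappa,\qquad h_j:=\lambda^j\ep\rho\Lambda^{-\kappa}.
\]
Let $P_0$ have coefficients $(V(t,\theta),0,0)$. Obtain $P_{j+1}$ from $P_j$ by Lemma~\ref{improve} at scale $h_j$. Denote the coefficients of $P_j$ by $(c_j,p_j,\Sigma_j)$, and put $R_j:=[\![w-P_j]\!]_{h_j}$.

If $\mu=1$, then \eqref{wlip} gives $R_0\le C\rho^{H-1/2}h_0^{-1/2}+L\le C\rho^H/h_0$. If $g=0$, then $|w|\le L\rho$ and $R_0\le C\rho/h_0$. In both cases $1+R_0\le C_2\ep^{-1}A$. Set
\[
B:=\bigl(C_2\ep^{-1}+2C_1\lambda^{-1-\delta}(1+M)\ep^H\bigr)A\ge1.
\]
We show by induction that $R_j\le B\lambda^{j\delta}$. Suppose this holds up to $j$. Summing the increments of the coefficients gives $1+R_j+|p_j|+|\Sigma_j|\le CB$. Since $\kappa\beta=2$,
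\[
\Lambda h_j^{\beta/2}\le C\ep^{\beta/2}\lambda^{j\delta},\qquad\Lambda^\kappa h_j^H\rho^{-\mu}\le A\ep^H\lambda^{j\delta}.
\]
Lemma~\ref{improve} now gives $R_{j+1}\le(\frac14+C\ep^{\beta/2}+\frac12)B\lambda^{(j+1)\delta}$. This closes the induction when $\ep\le\ep_0$, for a universal $\ep_0$.

The coefficients therefore converge to those of a model polynomial $P$, with $c=V(t,\theta)$, $|p|+|\Sigma|\le CB$ and $[\![w-P]\!]_{h_j}\le CB\lambda^{j\delta}$. Put $z:=s+|y|^2$. Choosing $j$ with $h_{j+1}<z\le h_j$ gives
\begin{equation}\label{expand}
|w-P|(s,y)\le CBh_0^{-\delta}z^{1+\delta},\qquad z\le h_0.
\end{equation}
For $z>h_0$, \eqref{crude} gives
\[
|w-P|\le C(z^H+\rho^{H-1/2}z^{1/2})+CB(z^{1/2}+z)\le C(B+\rho^{-1/2})h_0^{-2}z^{1+\delta}.
\]
With $\ep=\ep_0$, these bounds prove (R3). The form of $P$ is exactly equation \eqref{bellman} at $(t,\theta)$. Conditions (R1) and (R2) follow from \eqref{crude} and \eqref{LM}. The derivatives are unique and hence independent of $\ep$, so $|p|+|\Sigma|\le CB$ proves \eqref{NM}.
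\end{proof}

\subsection{Proof of Theorem~\ref{main}: Regularity}\label{app2}

We first prove the converse of Lemma~\ref{iterate}.

\begin{lemm}\label{compare}
Suppose that $V$ is $\nu$-regular, satisfies \eqref{bellman}, and obeys $|\pi_V(t,\theta)|\le N(T-t)^{H-\mu}\Lambda(t,\theta)^\kappa$ on $\cD$. Then \eqref{LM} holds with $M=C(1+N)$, even when the term with $\nu$ is omitted.
\end{lemm}

\begin{proof}
Let $(t,\theta),(t,\theta')\in\cD$. Let $X',Y'$ correspond to $(t,\theta')$ and a control $u$. Start from the other curve with the same driver, that is, put $\Theta_r:=\theta+\int_t^rk\rd Y'$. Then
\[
\Theta_r(r)-X'(r)=\theta(r)-\theta'(r).
\]
Put $\pi_r:=\pi_V(r,\Theta_r)$. By Lemma~\ref{ito}, \eqref{bellman} and \eqref{Hlip}, the drift of $V(r,\Theta_r)+\int_t^rf(s,X'(s),u(s))\rd s$ is
\[
\cH(r,X'(r),u(r),\pi_r)-F(r,\Theta_r(r),\pi_r)\ge-C(1+|\pi_r|)|\theta(r)-\theta'(r)|.
\]
By \eqref{path}, $\bE|\pi_r|\le CN(T-r)^{H-\mu}\Lambda(t,\theta)^\kappa$. Take expectations on $[t,t_1]$ and let $t_1\uparrow T$, using (R1). Since $V(T,\Theta_T)=g(X'(T)+\theta(T)-\theta'(T))$, we obtain
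\[
V(t,\theta)\le J(t,\theta';u)+C(1+N)\Lambda(t,\theta)^\kappa|\theta-\theta'|_{1,t}.
\]
Take the infimum over $u$, and then exchange $\theta$ and $\theta'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}, except uniqueness]
Suppose first that $\partial_sK$ is bounded, and fix an admissible $\nu>0$. Let $M$ be the smallest constant in \eqref{LM}. It is finite, since \eqref{crude} gives $M\le C/\nu$. Lemmas~\ref{iterate} and~\ref{compare} give
\[
M\le C(\ep^{-1}+M\ep^H),\qquad0<\ep\le\ep_0.
\]
Choose a universal $\ep$ with $C\ep^H\le1/2$. Then $M$ is bounded by a universal constant. Applying the two lemmas again gives \eqref{mainlip}, with a constant independent of $\nu$ and of $\sup|\partial_sK|$.

For a general kernel, take a smooth $\chi:[0,\infty)\to[0,1]$ with $\chi=0$ on $[0,1]$, $\chi=1$ on $[2,\infty)$ and $|\chi'|\le2$. The kernels $K_j(t,s):=\chi(j(t-s))K(t,s)$ satisfy Assumption~\ref{A1} with $9L$ in place of $L$, and each $\partial_sK_j$ is bounded. By Lemma~\ref{basic}, their value functionals differ from $V$ by at most $Cj^{-H}$. Thus $V$ satisfies \eqref{mainlip}. Lemma~\ref{iterate} with $\nu=0$ now shows that $V$ is a classical solution and gives \eqref{mainbound}.
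\end{proof}

\subsection{Proof of Theorem~\ref{verif} and of uniqueness: Verification}\label{app3}

Let $\Phi$ be any classical solution. In this subsection constants may depend on its constants in Definition~\ref{regular}. For any control, on any filtered space, Lemma~\ref{ito} and \eqref{bellman} give
\[
\bE\Bigl[\int_{t_0}^{t_1}f\rd r+\Phi(t_1,\Theta_{t_1})\Bigr]-\Phi(t_0,\theta)=\bE\int_{t_0}^{t_1}\cG\bigl(r,X(r),u(r),\pi_\Phi(r,\Theta_r)\bigr)\rd r,\qquad t_1<T.
\]
By (R1), \eqref{k1} and \eqref{bdg}, the first expectation differs from $J(t_0,\theta;u)$ by at most $C(T-t_1)^H$. Letting $t_1\uparrow T$ and using monotone convergence proves \eqref{gap} with $\Phi$ in place of $V$. In particular, $\Phi\le V$.

Now let $u^\Delta$ be the sampled outcome built from $\pi_\Phi$. By \eqref{sample}, Lemma~\ref{holder} and \eqref{path},
\[
J(t_0,\theta;u^\Delta)-\Phi(t_0,\theta)\le C(t_1-t_0)\Lambda(t_0,\theta)^n(T-t_1)^{-n}\Delta^\gamma+C(T-t_1)^H.
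\]
With $t_1:=\max\{t_0,T-\Delta^{\gamma/(2n)}\}$, the right side is at most $C\Lambda(t_0,\theta)^n\Delta^{\gamma H/(2n)}$. Hence $\Phi=V$ on $\cD$, and everywhere by density and (R1). This proves uniqueness in Theorem~\ref{main}. Taking $\Phi=V$ proves Theorem~\ref{verif}.\qed

\subsection{Proof of Theorem~\ref{strong}: The closed-loop system}\label{app4}

Constants may now depend on those in Assumption~\ref{A2}. We extend each input curve by a constant to the left of its initial time. Thus we work with $\theta\in C^\beta$, and we write $\Lambda(\theta):=\Lambda(0,\theta)$. By Lemma~\ref{moments}, $\Lambda(\Theta_t)\le\Lambda(\theta)+\xi$ for every driver.

\underline{H\"older continuity up to $T$.} Use the notation of Appendix~\ref{app1} with $\ep=\ep_0$, so that $B\le C\Lambda^\kappa$. The estimate \eqref{Xnear} is also valid with $h=\rho$. Since $g=0$, it gives
\[
|w(s,y)-(\rho-s)F_0(0,0)|\le C\Lambda\rho^{1+\beta},\qquad0\le s\le\rho,\ |y|\le\sqrt\rho.
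\]
Combine this with \eqref{expand} and \eqref{poly} at scale $h=\tau h_0/2$, where $\tau:=(\rho/T)^{\beta/2}$. We obtain
\[
|\pi_V(t,\theta)|\le C\Lambda^{\kappa+1}(\rho^\beta/\tau+\tau^\delta)\le C\Lambda^{\kappa+1}\rho^{\beta\delta/2}.
\]
Together with Lemma~\ref{holder}, this gives, for $t\le t'$ and $\fd\le1$,
\[
|\pi_V(t,\theta)-\pi_V(t',\theta')|\le C(\Lambda(\theta)+\Lambda(\theta'))^n\min\bigl\{(T-t')^{-n}\fd^\gamma,\ (T-t'+\fd)^\gamma\bigr\}.
\]
Use the first term if $T-t'\ge\fd^{\gamma/(2n)}$, and the second otherwise. After decreasing $\gamma$, and using \eqref{mainbound} for $\fd>1$, we get
\begin{equation}\label{global}
|\pi_V(t,\theta)|\le C\Lambda(\theta)^\kappa,\qquad|\pi_V(t,\theta)-\pi_V(t',\theta')|\le C(\Lambda(\theta)+\Lambda(\theta'))^n\fd^\gamma.
\end{equation}

\underline{Linearization.} Fix $\eta$ with $\ep:=|\eta|_\beta\le1$, and put $\Psi(t,\theta):=V(t,\theta+\eta)-V(t,\theta)$. This functional is $0$-regular, $|\Psi|\le C\ep$, and $\Psi(T,\cdot)=0$.

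Since the minimizer is unique, $F$ is $C^1$ in $(x,\pi)$, and its gradient is that of $\cH$ at $\hat u$. Let $(\bar c,\bar b,\frac12\bar a)(t,\theta)$ be the average of this gradient over the segment from $(\theta(t),\pi_V(t,\theta))$ to $(\theta(t)+\eta(t),\pi_V(t,\theta+\eta))$. Subtracting the two Bellman equations gives
\begin{equation}\label{linear}
\partial_t\Psi+\tfrac12\tr(\bar aD^2\Psi)+\langle\bar b,D\Psi\rangle+\langle\bar c,\eta(t)\rangle=0.
\end{equation}
We have $|\bar b|\le L$, $|\bar a^{1/2}|\le L$ and $\bar a\ge L^{-1}I_m$. By Assumption~\ref{A2} and \eqref{global}, there are $C,n,\gamma$, independent of $\eta$, such that
\begin{equation}\label{coef}
|\bar c(t,\theta)|\le C\Lambda(\theta)^n,\qquad|(\bar a,\bar b,\bar c)(t,\theta)-(\bar a,\bar b,\bar c)(t',\theta')|\le C(\Lambda(\theta)+\Lambda(\theta'))^n\fd^\gamma.
\end{equation}
From now on these $n$ and $\gamma$ are fixed. Put
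\[
n_1:=\max\Bigl\{\kappa,\frac{n+1}{\beta\gamma}\Bigr\},\qquad N:=\sup_{t<T,\ \theta\in C^\beta}\frac{|\pi_\Psi(t,\theta)|}{\Lambda(\theta)^{n_1}}.
\]
By \eqref{global}, $N<\infty$. To prove \eqref{pilip} we must show that $N\le C\ep$.

By Lemma~\ref{ito} and \eqref{linear}, along any driver the process $\Psi(r,\Theta_r)$ has drift
\begin{equation}\label{drift}
-\langle\bar c,\eta(r)\rangle+\langle b_r-\bar b,D\Psi\rangle+\tfrac12\tr\bigl((\sigma_r\sigma_r^\top-\bar a)D^2\Psi\bigr),
\end{equation}
with all functionals evaluated at $(r,\Theta_r)$. By \eqref{global}, this remains valid up to $T$.

\underline{A comparison estimate for $\Psi$.} Given $t,\theta,\theta'$, construct $\Theta$ from $(t,\theta)$ recursively, using the driver with coefficients $(\bar b,\bar a^{1/2})(r_i,\Theta_{r_i})$ on the intervals $[r_i,r_{i+1})$ of a grid. Apply \eqref{drift} to $\Theta$ and to $\Theta+\theta'-\theta$, subtract, and take expectations. By \eqref{coef} and \eqref{path}, the errors due to the grid vanish with the mesh. This leaves
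\begin{equation}\label{Psicomp}
|\Psi(t,\theta)-\Psi(t,\theta')|\le C(N+\ep)(\Lambda(\theta)+\Lambda(\theta'))^{n_1+n}\int_t^T\bigl(|\theta(r)-\theta'(r)|+|\theta-\theta'|_{2,r}\bigr)^\gamma\rd r.
\end{equation}

\underline{A Gaussian driver.} Fix $(t,\theta)$ and put
\[
\Lambda:=\Lambda(\theta),\qquad N_*:=(N+\ep)\Lambda^{n_1+n+1},\qquad\bar\sigma:=\bar a(t,\theta)^{1/2}.
\]
Let $\bar W$ be an $m$-dimensional Brownian motion. Use the driver $Y(t+s):=\bar b(t,\theta)s+\bar\sigma\bar W(s)$, and write $\Psi_s:=\Psi(t+s,\Theta_{t+s})$. Let $e_s$ be the drift of $\Psi_s$. Then $e_0$ is deterministic, and \eqref{drift}, \eqref{coef} and \eqref{path} give
\begin{equation}\label{almostmart}
\|e_s-e_0\|_2\le CN_*s^{\beta\gamma}.
\end{equation}

Fix an integer $n_2\ge2/\gamma$. For $0<h\le T-t$, let $\Pi_h$ be the orthogonal projection of $L^2(0,h)$ onto the polynomials of degree less than $n_2$. Let $\cA_h$ be the $\sigma$-field generated by the Wiener integrals of these polynomials over $[0,h]$. Put $\tilde\Theta:=\bE[\Theta_{t+h}\mid\cA_h]$ and $\tilde\Psi_h:=\Psi(t+h,\tilde\Theta)$. By Jensen's inequality, $\|\Lambda(\tilde\Theta)\|_q\le C_q\Lambda$. For $r\ge t+h$,
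\[
\|\Theta_{t+h}(r)-\tilde\Theta(r)\|_q=\Bigl\|\int_0^h(I-\Pi_h)[K(r,t+\cdot)](s)\,\bar\sigma\rd\bar W(s)\Bigr\|_q\le C_qh^H\Bigl(\frac h{r-t}\Bigr)^{n_2}.
\]
Here we use Taylor's theorem and Assumption~\ref{A2} if $r\ge t+2h$, and the bound on $K$ otherwise. The right side decreases in $r$, so up to a constant it also bounds the $L^q$ norm of $|\Theta_{t+h}-\tilde\Theta|_{2,r}$. Since $n_2\gamma\ge2$, \eqref{Psicomp} gives
\begin{equation}\label{almostfinite}
\|\Psi_h-\tilde\Psi_h\|_2\le CN_*h^{1+H\gamma}\le CN_*h^{1+\beta\gamma}.
\end{equation}

\underline{Recovering the derivatives.} Let $\varphi_h$ be the polynomial of degree less than $n_2$ such that $\int_0^h\varphi_hQ\rd s=Q(0)$ for every polynomial $Q$ of degree less than $n_2$. By scaling, $\int_0^h\varphi_h^2\rd s=C/h$. Define
\[
\zeta_h:=\int_0^h\varphi_h\rd\bar W,\qquad\Xi_h:=\bigl(\zeta_h,\ \zeta_h\zeta_h^\top-\bE[\zeta_h\zeta_h^\top]\bigr),\qquad\mathsf m_h:=\bE[\Psi_h\Xi_h].
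\]
Then $\bE[\Xi_h]=0$ and $\|\Xi_h\|_2\le C/h$. Since $\bE[\bar W(h)\zeta_h^\top]=I_m$, the expansion \eqref{onestep} and the formula for Gaussian moments give
\begin{equation}\label{limit}
\lim_{h\downarrow0}\mathsf m_h=\bigl(\bar\sigma D\Psi(t,\theta),\ \bar\sigma D^2\Psi(t,\theta)\bar\sigma\bigr).
\end{equation}
The function $\varphi_{h/2}\mathbf 1_{[0,h/2]}-\varphi_h$ is orthogonal to the range of $\Pi_h$. Hence $\zeta_{h/2}-\zeta_h$ is independent of $\cA_h$, and $\bE[\Xi_{h/2}\mid\cA_h]=\Xi_h$. As $\tilde\Psi_h$ is $\cA_h$-measurable,
\[
\mathsf m_h-\mathsf m_{h/2}=\bE\bigl[(\Psi_h-\tilde\Psi_h)(\Xi_h-\Xi_{h/2})\bigr]+\bE\Bigl[\Xi_{h/2}\int_{h/2}^h(e_s-e_0)\rd s\Bigr].
\]
By \eqref{almostmart} and \eqref{almostfinite}, $|\mathsf m_h-\mathsf m_{h/2}|\le CN_*h^{\beta\gamma}$. Summing over dyadic scales, and using \eqref{limit} and ellipticity, gives
\[
|\pi_\Psi(t,\theta)|\le C|\mathsf m_h|+CN_*h^{\beta\gamma}.
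\]

Take $h:=\min\{T-t,\tau\Lambda^{-n_1}\}$ with $\tau\in(0,1)$. If $h=T-t$, then $\mathsf m_h=0$. Otherwise $|\mathsf m_h|\le C\ep\tau^{-1}\Lambda^{n_1}$. By the choice of $n_1$, we have $\Lambda^{n+1}h^{\beta\gamma}\le\tau^{\beta\gamma}$. Thus
\[
N\le C\ep\tau^{-1}+C\tau^{\beta\gamma}(N+\ep).
\]
Choosing $\tau$ small gives $N\le C\ep$. This proves \eqref{pilip}.

\underline{Strong solvability and optimality.} Put $(\hat b,\hat\sigma)(t,\theta):=(b,\sigma)(t,\theta(t),\mathbf u(t,\theta))$. These coefficients are bounded by $L$. By Assumption~\ref{A2}, \eqref{global} and \eqref{pilip}, they are Lipschitz for $|\cdot|_\beta$ on each set $\{\Lambda\le j\}$, uniformly in $t$. Multiply them by a Lipschitz cutoff of $\Lambda(\theta)$ that equals one on $\{\Lambda\le j\}$ and zero on $\{\Lambda\ge2j\}$. They are then globally Lipschitz.

For two drivers from $t_0$ and large $q$, Lemma~\ref{moments} gives
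\[
\bE\Bigl[\sup_{r\le t}|\Theta_r-\Theta'_r|_\beta^q\Bigr]\le C_q\int_{t_0}^t\bE\bigl[(|b_s-b'_s|+|\sigma_s-\sigma'_s|)^q\bigr]\rd s.
\]
Picard iteration on the coefficient processes therefore gives a unique strong solution of each truncated system. The same inequality for stopped drivers, with Gronwall's lemma, shows that two solutions agree until one of them leaves $\{\Lambda\le j\}$. The probability of leaving this set tends to zero as $j\to\infty$, uniformly over drivers, because $\sup_t\Lambda(\Theta_t)\le\Lambda(\theta)+\xi$. Hence \eqref{closed} has a pathwise unique strong solution.

Its outcome is optimal by \eqref{gap}. Conversely, \eqref{gap} and uniqueness of the minimizer show that every optimal control satisfies $u(t)=\mathbf u(t,\Theta_t)$ for a.e.\ $(t,\omega)$. It therefore solves \eqref{closed} and equals this outcome.\qed

\end{document}
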